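\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}

\renewcommand\ge{\geqslant}
\renewcommand\le{\leqslant}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\fg{\mathfrak g}
\newcommand\fh{\mathfrak h}
\newcommand\fa{\mathfrak a}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ad{ad}
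\DeclareMathOperator\rk{rk}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\mult{mult}

\begin{document}

\title{Negative curves and monodromy on algebraic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a linear representation, with semisimple algebraic monodromy group, of the
fundamental group of a Zariski open part of a smooth complex projective surface.
We prove that the curves along which this group drops in dimension have
self-intersection and $\delta$-invariant growing like the square of their degree.
Only finitely many of them are therefore negative. For representations of the
fundamental group of the complete surface, the estimate depends on the
representation only through the dimension of the group. This extends the finiteness
of negative Shimura curves on Hilbert modular surfaces to arbitrary surfaces, with
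no arithmetic or Hodge theoretic assumption. For reductive groups finiteness fails,
but we show that negativity is still bounded.
\end{abstract}

\section{Introduction}

Little is known about how negative the curves on a fixed complex surface can be.
Throughout this note a curve is reduced and irreducible, and it is called negative
if $C^2<0$. The guiding problem is the following.

\begin{conjecture}[Bounded Negativity Conjecture]\label{bnc}
On a smooth complex projective surface the self-intersections of curves are bounded
from below.
\end{conjecture}

Bauer, Harbourne, Knutsen, K\"uronya, M\"uller-Stach, Roulleau and Szemberg
\cite[Proposition~3.5]{BHK} ruled out a natural source of counterexamples. They
proved that Shimura curves on a compact quaternionic Hilbert modular surface satisfy
$C^2\ge-6c_2$, and that only finitely many are negative. Their tool is an
inequality of Miyaoka \cite{Miy}. By means of Ratner's theorems, M\"oller and
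Toledo \cite{MT} and Koziarz and Maubon \cite{KM} extended the finiteness to ball
quotients and found the asymptotics of $C^2$. Samol \cite{Sam} gave effective bounds
on Hilbert modular surfaces with cusps. All these results concern totally geodesic
curves on locally symmetric surfaces. On an arbitrary surface, bounded negativity is
known for curves of bounded genus \cite{BHK,Hao}.

One feature of a Shimura curve makes sense on every surface: its fundamental group
is not Zariski dense in a representation of the ambient fundamental group. Let $X$
be a smooth complex projective surface, let $U\subset X$ be a dense Zariski open
set, and let
$$\rho:\pi_1(U)\to\GL_N(\CC)$$
be a representation. Write $G$ for the Zariski closure of its image and $G^0$ for
the identity component. For a curve $C\subset X$ meeting $U$, let $C^\circ$ be the
normalization of $C\cap U$, and let $G_C\subset G$ be the Zariski closure of the
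image of $\pi_1(C^\circ)$. We call $C$ \emph{special} for $\rho$ if
$\dim G_C<\dim G$. This leads to three questions.

\begin{itemize}
\item[(1)] If $G^0$ is semisimple, are there only finitely many negative special
curves, whatever $X$ and $\rho$ may be?
\item[(2)] Can one finite set of exceptions serve for many representations at once?
\item[(3)] What survives if $G^0$ is only reductive?
\end{itemize}

Our main result answers the first two. Let $g(C)$ be the geometric genus of $C$, and
define $\delta(C)\ge0$ by
\begin{equation}\label{adj}
C^2+K_X\cdot C=2g(C)-2+2\delta(C).
\end{equation}

\begin{theorem}\label{main}
Let $H$ be an ample divisor on $X$, and suppose that $G^0$ is semisimple. There are
constants $\eps>0$ and $b$ such that every special curve $C$ satisfies
$$
C^2\ge\eps\,(H\cdot C)^2-b\qquad\text{and}\qquad\delta(C)\ge\eps\,(H\cdot C)^2-b .
$$
In particular, only finitely many special curves are negative, and the smooth ones
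have bounded degree. If $U=X$, then $\eps$ and $b$ depend only on $X$, $H$ and
$\dim G$.
\end{theorem}

The exponent $2$ is optimal by the Hodge index theorem. The representation need not
be integral, discrete or of Hodge type, and nothing is assumed about its monodromy
at infinity. For Shimura curves the theorem applies on every smooth birational
model. This includes the resolution of the cusps, a case left open in
\cite[Section~1]{MT}. The theorem may also be read as a Lefschetz theorem for
negative curves. In this form it complements that of Nori \cite{Nor}, which concerns
nodal curves with $C^2>2\delta(C)$. Our constants are not explicit, and we do not
settle Conjecture~\ref{bnc}, since curves with full monodromy are not covered.

Section~\ref{s-higgs} collects the facts on Higgs bundles that we need. In
Section~\ref{s-flat} we put a parabolic weight of size $1/(H\cdot C)$ on a flat
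section along $C$, and we vary the polarization until stability breaks down.
Modifying a bundle along a curve and applying Bogomolov's inequality is the idea
behind Bogomolov's restriction theorem, and small fractional weights are used in
\cite{Miy}. Section~\ref{s-special} deduces Theorem~\ref{main}, first for
representations with unbounded image. To reach the others we adapt a counting
argument of Esnault and Groechenig \cite{EG}. In Section~\ref{s-red} we take up the
third question and prove bounded negativity of special curves for every semisimple
representation.

\section{Parabolic Higgs bundles}\label{s-higgs}

Let $D\subset X$ be a simple normal crossing divisor, possibly empty, and let
$U=X\setminus D$. A parabolic Higgs bundle $E$ on $(X,D)$ is a vector bundle with a
logarithmic Higgs field $\theta$ and, along each component of $D$, a
$\theta$-invariant increasing filtration by subbundles with real weights in
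$(-1,0]$. We follow the conventions of \cite{Moc06}, and $c_1$, $\ch_2$ always
denote the \emph{parabolic} classes. A \emph{subobject} $S\subset E$ is a saturated
$\theta$-invariant subsheaf with the induced weights. For $r=\rk E$ and $s=\rk S$ put
$$
\Delta(E)=c_1(E)^2-2r\ch_2(E),\qquad \xi(S)=c_1(S)-\frac sr\,c_1(E).
$$
Bogomolov's inequality says that $\Delta\ge0$ for torsion free logarithmic Higgs
sheaves that are slope semistable for an ample class; see \cite[Theorem~6.5]{Moc06}
and \cite{Lan}. We use it through the usual estimate for walls of stability.

\begin{lemma}\label{wall}
Let $M$ be a nef real class with $M^2>0$, and suppose that $\xi(S)\cdot M\le0$ for
all subobjects $S\subset E$. Then $\Delta(E)\ge0$. Moreover
$-\xi(S)^2\le\Delta(E)/4$ whenever $\xi(S)\cdot M=0$.
\end{lemma}

\begin{proof}
Consider first ordinary torsion free logarithmic Higgs sheaves, with $M$ ample. If
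the Harder--Narasimhan slopes of such a sheaf $Q$ lie in an interval of length
$\eta$, then Bogomolov's inequality for its graded pieces and the Hodge index
theorem give
\begin{equation}\label{almost}
\Delta(Q)\ge-(\rk Q)^2\eta^2/M^2 .
\end{equation}
For $0<s<r$ we also have the identity
\begin{equation}\label{additive}
\frac{\Delta(E)}r=\frac{\Delta(S)}s+\frac{\Delta(E/S)}{r-s}
-\frac{r}{s(r-s)}\,\xi(S)^2 .
\end{equation}

In the general case, move the weights by $O(\eta)$ to rational numbers, keeping
their order. Add to $M$ an ample class of size $O(\eta)$ so that it becomes
rational. The first Chern classes of subsheaves of $E$ are bounded above by a fixed
class, with effective difference. Hence every subobject now has slope at most that
of $E$ plus $O(\eta)$.

On a suitable Galois Kawamata cover, $E$ becomes an ordinary equivariant logarithmic
Higgs bundle. Its subobjects correspond to the invariant saturated Higgs subsheaves,
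and parabolic Chern classes pull back to ordinary ones \cite{Bis}.
Harder--Narasimhan filtrations are Galois invariant. So, after dividing intersection
numbers by the degree of the cover, the Harder--Narasimhan slopes of $E$ lie in an
interval of length $O(\eta)$. The same holds for $S$ and $E/S$ if originally
$\xi(S)\cdot M=0$. Apply \eqref{almost} and \eqref{additive}, let $\eta\to0$, and
use $s(r-s)\le r^2/4$.
\end{proof}

The next statement is due to Corlette and Simpson in the projective case, and to
Jost--Zuo and Mochizuki in general. See \cite[Part~5]{Moc07} for existence and (a),
\cite[Chapter~5]{Moc06} for (b), and \cite[Section~21.3]{Moc11} for (c).

\begin{theorem}\label{nah}
A local system $V$ on a smooth quasi-projective variety is semisimple if and only if
it has a tame purely imaginary pluriharmonic metric $h$. Write
$\nabla=\partial_h+\bar\partial+\theta+\theta^*$ for the resulting decomposition of
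the flat connection.
\begin{itemize}
\item[\rm(a)] Such metrics are preserved by tensor constructions and by algebraic
pull-backs. Global flat sections are annihilated by each of the four summands of
$\nabla$.
\item[\rm(b)] On $U=X\setminus D$, the orders of growth of $h$ extend
$(V,\bar\partial,\theta)$ to a parabolic Higgs bundle $E$ with $c_1(E)\equiv0$ and
$\ch_2(E)=0$.
\item[\rm(c)] Let $D=\{\prod z_i=0\}$ locally, and let $(e_j)$ be a frame of $E$
adapted to the filtrations, with $e_j$ of weight $a_{ij}$ along $z_i=0$. The Gram
matrix of the sections $e_j\prod_i|z_i|^{a_{ij}}$ and its inverse are bounded by a
power of $-\log|\prod z_i|$.
\end{itemize}
\end{theorem}

In particular $G_C$ is reductive if $G$ is. Applying (a) to flat projectors, we see
that local subsystems of $V$ give direct summands of $E$.

For a subobject $S$ of the bundle $E$ in (b) we write $P_S=-c_1(S)$. Let
$C\not\subset D$ be a curve and $v$ a flat section of $V$ over $C^\circ$. We say
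that $v$ \emph{lies in} $S$ if $v(x)\in S_x$ for general $x\in C$. We denote by
$\langle v\rangle\subset V$ the local subsystem on $U$ spanned by the monodromy
translates of $v(x)$.

\begin{lemma}\label{positivity}
Let $S\subset E$ be a subobject and $P=P_S$.
\begin{itemize}
\item[\rm(i)] The class $P$ is nef. If $P\equiv0$, then $S|_U$ is a flat subbundle.
\item[\rm(ii)] If $P^2=0$, $P\cdot C>0$ and $v$ lies in $S$, then
$\langle v\rangle\subset S|_U$.
\end{itemize}
\end{lemma}

\begin{proof}
Outside a finite set $S$ is a subbundle. Let $\pi$ be the orthogonal projector onto
it, let $\sigma$ be a local generator of $\det S$, and put
$\Theta=dd^c\log|\sigma|_h^2$ on the part of $U$ where $\pi$ is defined. By the
Chern--Weil formula \cite[Lemma~3.2]{Sim}, for a tangent vector $\tau$ of type
$(1,0)$ we have, up to a positive constant,
$$
\Theta(\tau,\bar\tau)=|\bar\partial_{\bar\tau}\pi|^2+|[\theta(\tau),\pi]|^2 .
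$$
Thus $\Theta\ge0$. Since $\pi$ is self-adjoint, $\nabla\pi$ vanishes in every null
direction of $\Theta$.

Let $a_i$ be the weight of $\sigma$ along $z_i=0$ and put
$\psi=\log|\sigma|_h^2+\sum a_i\log|z_i|^2$. Expand $\sigma$ in an adapted frame.
Theorem~\ref{nah}(c) gives
\begin{equation}\label{psi}
\psi=\log\Big(\sum_I|g_I|^2\prod_i|z_i|^{2b_{iI}}\Big)
+O\Big(\log\big(-\log|{\textstyle\prod z_i}|\big)\Big),
\end{equation}
where the $g_I$ are holomorphic, $b_{iI}\ge0$, and the sum has only isolated zeros.
Away from $D$ the error term is $O(1)$. Hence $\psi$ extends as a plurisubharmonic
function. The current $dd^c\psi$ represents $P$, and its Lelong numbers are positive
exactly at those isolated zeros. On a surface, a closed positive current without
divisorial part has nef class \cite[Corollary~6.4]{Dem92}. So $P$ is nef. If
$P\equiv0$, then $\Theta=0$ and $\pi$ is flat. This proves (i).

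Suppose that $P^2=0$. Blowing up a point of Lelong number $\nu>0$ and removing the
divisorial part of the current would give a nef class of square $-\nu^2$. So the sum
in \eqref{psi} has no zeros. It follows that $S|_U$ is a subbundle and that
\begin{equation}\label{integral}
P\cdot C=\int_{C^\circ}\Theta .
\end{equation}
By \cite{Bou} we have $\int_U\Theta^2\le\operatorname{vol}(P)=P^2=0$. Thus $\Theta$
has rank at most one.

If $P\cdot C>0$, choose a smooth point $x$ of $C\cap U$ at which $\Theta|_C\ne0$.
Near $x$ the kernel of the closed form $\Theta$ is a smooth foliation transverse to
$C$, and $\pi$ is flat along its leaves. Extend $v$ to a flat section $\tilde v$ on
a neighbourhood of $x$ in $U$. Then $(1-\pi)\tilde v$ is flat along the leaves and
vanishes on $C$. Hence it vanishes near $x$. The metric $h$ is real analytic by
elliptic regularity, and so is $\pi$. Therefore $(1-\pi)\tilde v$ vanishes on the
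whole universal cover of $U$. This is (ii).
\end{proof}

\begin{lemma}\label{null}
If $P$ is a non-zero nef real class, the curves with $P\cdot C=0$ have bounded
degree.
\end{lemma}

\begin{proof}
This is clear if $P^2>0$. If $P^2=0$, the negative curves in $P^\perp$ give
non-zero vectors in the negative definite space $P^\perp/\R P$ with pairwise
non-negative products. So there are finitely many of them. The other curves in
$P^\perp$ have classes proportional to $P$ and are pairwise disjoint. If there are
at least three, they are all supports of fibres of one morphism to a curve
\cite[Theorem~2.1]{Tot}.
\end{proof}

\section{Flat sections along curves with few singularities}\label{s-flat}

Call a sequence of curves $C_n\subset X$ \emph{almost smooth} if
$$
H\cdot C_n\to\infty\qquad\text{and}\qquad\delta(C_n)=o\big((H\cdot C_n)^2\big).
$$
This does not depend on $H$. We need to control the cost of resolving a curve.

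\begin{lemma}\label{resolve}
Let $C\not\subset D$ be a curve. There is a sequence of point blow-ups
$\mu:X'\to X$ such that the proper transform $C'$ is smooth, $C'+D'$ has simple
normal crossings for $D'=\mu^{-1}(D)_{\rm red}$, and
$$
C'^2\ge C^2-4\delta(C)-2\,C\cdot D .
$$
\end{lemma}

\begin{proof}
First blow up the singular points of $C$, including the infinitely near ones. If
$m_i\ge2$ are their multiplicities, the self-intersection drops by
$\sum m_i^2\le2\sum m_i(m_i-1)=4\delta(C)$. The curve is now smooth, and it meets
the reduced preimage of $D$ with total multiplicity at most $C\cdot D$.

Next blow up the points where the local multiplicity is at least two. At a node of
the boundary this lowers the multiplicity by one. At a smooth point it keeps the
multiplicity and moves the intersection to a node. So at most $2\,C\cdot D$ blow-ups
are needed, and each lowers the self-intersection by one.
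\end{proof}

The central step of the paper is the following.

\begin{proposition}\label{core}
Let $V_n$ be semisimple local systems on $U=X\setminus D$ of rank at most $R$, whose
Higgs bundles $E_n$ have weights in a fixed finite set. Let $S_n\subset E_n$ be
subobjects with $P_{S_n}\cdot H\le p$ for a fixed $p$. Let $C_n\not\subset D$ be
curves, and let $v_n$ be flat sections of $V_n$ over $C_n^\circ$. If $v_n$ lies in
$S_n$ and $\langle v_n\rangle\not\subset S_n$ for all $n$, then $(C_n)$ is not
almost smooth.
\end{proposition}

\begin{proof}
Assume that it is. We take $n$ large, drop it from the notation, and put
$d=H\cdot C$. Let $F\subset E$ be the direct summand corresponding to
$\langle v\rangle$, and let $r\le R$ be its rank. Theorem~\ref{nah} and
Lemma~\ref{positivity} apply to $F$. Call a subobject $A\subsetneq F$ \emph{marked}
if $v$ lies in $A$.

\smallskip
\emph{Step 1. There is a marked subobject $T$ with $P_T\cdot H\le p$.}
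Let $T=S\cap F\subsetneq F$, and let $T'$ be the saturation of $S+F$. The map
$F/T\to T'/S$ is generically an isomorphism, and it does not increase the quotient
norms. Taking its determinant, we see that $P_S-P_{T'}-P_T$ is the class of an
effective real divisor. Every curve not in $D$ along which the map degenerates
occurs in this divisor with coefficient at least one. As $P_T$ and $P_{T'}$ are nef,
we get $P_T\cdot H\le p$, and every such curve has degree at most $p$. For $d>p$ we
therefore have $S_x\cap F_x=T_x$ at general points of $C$. So $T$ is marked. In
particular $r\ge2$.

\smallskip
\emph{Step 2. A finite set of classes.}
Put $t=Rp+1$. Each $P_A$ is an integral class plus one of finitely many real
combinations of the components of $D$. So, for all $n$ together, the non-zero
classes $P_A$ with $P_A\cdot H\le2t$ form a finite set $\Pi$ of nef classes.

By Lemma~\ref{null} we may assume that $P\cdot C>0$ for all $P\in\Pi$. The big
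classes in $\Pi$ can be written as $\gamma H$ plus an effective real divisor, with a
fixed $\gamma>0$. So we may also assume that $P\cdot C\ge\gamma d$ for these. A
marked subobject $A$ does not contain $\langle v\rangle$. Lemma~\ref{positivity}
therefore shows that $P_A\not\equiv0$, and that
\begin{equation}\label{marked}
\text{either}\quad P_A\cdot H>2t,\qquad\text{or}\quad
P_A\in\Pi,\quad P_A^2>0,\quad P_A\cdot C\ge\gamma d .
\end{equation}

\smallskip
\emph{Step 3. A weight along $C$.}
Take $\mu:X'\to X$ as in Lemma~\ref{resolve}. Pull back $\langle v\rangle$ with its
metric, and let $F'$ be the associated Higgs bundle on $(X',D')$. By
Theorem~\ref{nah}(a), the section $v$ is holomorphic on $C^\circ=C'\setminus D'$,
has constant norm, and is killed by the restricted Higgs field. By
Theorem~\ref{nah}(c), it spans a line subbundle $L\subset F'|_{C'}$ of parabolic
degree zero.

For $0<a<1$, give $L$ the weight $-a$ and $F'|_{C'}/L$ the weight $0$. The Higgs
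field has no pole along $C'$ and its restriction to $C'$ kills $L$. So this defines
a parabolic Higgs bundle $F_a$ on $(X',D'+C')$. We have
$$
c_1(F_a)\equiv aC',\qquad
\ch_2(F_a)=\ch_2(F')+a\deg_{\rm par}L+\tfrac12a^2C'^2=\tfrac12a^2C'^2,
$$
and hence
\begin{equation}\label{disc}
\Delta(F_a)=-(r-1)\,a^2\,C'^2 .
\end{equation}
Subobjects of $F_a$ and of $F$ correspond through their generic fibres. For a proper
subobject $A$ of rank $s$, with $\xi(A)$ computed in $F_a$, put
$\zeta_A=\mu_*\xi(A)$. Then
\begin{equation}\label{zeta}
\zeta_A=\begin{cases}
-P_A+(1-\frac sr)\,aC&\text{if $A$ is marked,}\\[2pt]
-P_A-\frac sr\,aC&\text{otherwise.}
\end{cases}
\end{equation}
Note that $\xi(A)\cdot\mu^*M=\zeta_A\cdot M$ for every class $M$ on $X$, and that
$\zeta_A^2\ge\xi(A)^2$.

If $a$ is small enough, \eqref{marked} and \eqref{zeta} give $\zeta_A\cdot H\le0$
for all $A$. Lemma~\ref{wall} and \eqref{disc} then show that $C'^2\le0$. Combining
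this with Lemma~\ref{resolve} and with $C^2\ge-2-K_X\cdot C$, we obtain
\begin{equation}\label{small}
C^2=o(d^2),\qquad C'^2=o(d^2).
\end{equation}

\smallskip
\emph{Step 4. The wall.}
Now take $a=t/d$ and write $c=aC$. Then $c\cdot H=t$. By \eqref{disc} and
\eqref{small}, both $c^2$ and $\Delta(F_a)$ tend to $0$. Consider
$$
M_\lambda=H+\lambda c,\qquad 0\le\lambda\le2/\gamma .
$$
For large $n$ we have $0\le c\cdot M_\lambda\le2t$ throughout this interval. Hence
$M_\lambda$ is nef and $M_\lambda^2\ge H^2$.

If $A$ is not marked, or if $P_A\cdot H>2t$, then $\zeta_A\cdot M_\lambda\le0$ for
all these $\lambda$. The remaining subobjects give finitely many affine functions
$\lambda\mapsto\zeta_A\cdot M_\lambda$. They are all negative at $\lambda=2/\gamma$,
because there $P_A\cdot M_\lambda>2t$ by \eqref{marked}. At $\lambda=0$ one of them
is positive, since $\zeta_T\cdot H\ge-p+t/R>0$. So their maximum vanishes for some
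$\lambda$. Apply Lemma~\ref{wall} to $F_a$ and $\mu^*M_\lambda$. We get a marked $A$
with $P_A\in\Pi$ and $P_A^2>0$ such that
$$
\zeta_A\cdot M_\lambda=0,\qquad \zeta_A^2\ge-\Delta(F_a)/4 .
$$

Pass to a subsequence along which $P=P_A$ and $\beta=1-s/r$ are constant, and along
which $c$ and $M_\lambda$ converge to $c_\infty$ and $M_\infty$. The class
$\beta c_\infty-P$ has non-negative square and is orthogonal to $M_\infty$, and
$M_\infty^2>0$. By the Hodge index theorem it is zero. Then
$P^2=\beta^2c_\infty^2=0$, a contradiction.
\end{proof}

\section{Negativity of special curves}\label{s-special}

\subsection{Representations with unbounded image}

We now construct the subobjects required by Proposition~\ref{core}. Let $G$ be a
non-trivial connected semisimple group of adjoint type, with Lie algebra $\fg$. Let
$\fh$ be the Lie algebra of a reductive algebraic subgroup. The Killing form of
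$\fg$ is negative definite on a compact form of $\fh$, so $\fg=\fh\oplus\fh^\perp$.

\begin{lemma}\label{lie}
Suppose that $\fh$ contains no non-zero ideal of $\fg$. If $\fa\subset\fg$ is a
subspace of dimension at most two, then $\Ad(g)\fh\cap\fa=0$ for general $g\in G$.
\end{lemma}

\begin{proof}
The elements of $\fh$ commuting with $\fh^\perp$ form an ideal of $\fg$, which must
be zero. So for $0\ne y\in\fh$, the map $\ad y$ on $\fh^\perp\cong\fg/\fh$ is
non-zero. It is skew for a non-degenerate symmetric form, so its rank is at least
two.

For $0\ne x\in\fa$ consider the map $G\to\fg/\fh$, $g\mapsto\Ad(g^{-1})x$. By what
we have just seen, its differential has rank at least two at each of its zeros. Its
zero set therefore has codimension at least two. The union of these sets over
$[x]\in\mathbb P(\fa)$ is not dense in $G$.
\end{proof}

\begin{proposition}\label{unbounded}
Let $U=X\setminus D$, and let $\rho_n:\pi_1(U)\to G$ have Zariski dense and
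unbounded image. Assume that all $\rho_n$ are equal, or that $D=\emptyset$. Let
$C_n\not\subset D$ be curves such that the Lie algebra of $G_{C_n}$, formed with
$\rho_n$, contains no non-zero ideal of $\fg$. Then $(C_n)$ is not almost smooth.
\end{proposition}

\begin{proof}
Assume that it is, and drop the index $n$. Let $\fh$ be the Lie algebra of $G_C$,
and let $E$ be the Higgs bundle of the adjoint local system $\fg$. The bracket is a
flat tensor, so $\theta$ acts by derivations. Thus $\theta=\ad\vartheta$ for a map
$\vartheta:T_X(-\log D)\to E$. It is non-zero, since otherwise $\nabla$ would
preserve the metric and $\rho$ would be bounded. Its image $\fa_x\subset E_x$ is
abelian, because $\theta\wedge\theta=0$.

Let $k\in\{1,2\}$ be the generic rank of $\vartheta$. Let $L\subset\Lambda^kE$ be
the saturated image of $\Lambda^k\vartheta$. This is a line bundle killed by
$\theta$. If $Z$ is the divisor of zeros of $\Lambda^k\vartheta$, then $L^{-1}(Z)$
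is a subsheaf of $\Omega_X^k(\log D)$. Since $P_L$ is nef, both $P_L\cdot H$ and
$Z\cdot H$ are bounded independently of $n$. In particular $C\not\subset Z$ for
large $n$.

We claim that, for large $n$, the map $\vartheta$ does not vanish on the tangent
line at a general point of $C$. This is clear for $k=2$. For $k=1$ we must bound the
degrees of the algebraic leaves of the foliation $\ker\vartheta$. If $\rho$ is
fixed, we use Jouanolou's theorem \cite{Jou}: a foliation has finitely many
algebraic leaves or a rational first integral. Suppose that $D=\emptyset$. Then
$P_L\not\equiv0$ by Lemma~\ref{positivity}(i), as $\fg$ has no one-dimensional
ideal. Also $P_L^2=0$, because $\Omega^1_X$ contains no big line bundle by
Bogomolov's theorem. The proof of Lemma~\ref{positivity} gives a smooth
semipositive curvature form $\Theta$ on $L^{-1}\subset\Omega_X^1$. Such a form
vanishes along the leaves, by the main theorem of \cite{Dem02}. So algebraic leaves
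are orthogonal to $P_L$, by \eqref{integral}. There are finitely many possibilities
for $P_L$, and Lemma~\ref{null} proves the claim.

Let $V=\End(\Lambda^k\fg)$, and let $S$ be the subsheaf of its Higgs bundle formed
by the endomorphisms that kill $L$. This is a subobject, and
$P_S=\dim(\Lambda^k\fg)\,P_L$ has bounded degree. Over $C^\circ$, the projector $q$
onto $\fh^\perp$ with kernel $\fh$ is flat. So $v=\Lambda^kq$ is a flat section of
$V$ over $C^\circ$.

Let $\tau\neq0$ be tangent to $C$ at a general point $x$. By Theorem~\ref{nah}(a),
$\theta(\tau)$ kills all $G_C$-invariant tensors. A reductive group is the
stabilizer of its invariant tensors, so $0\ne\vartheta(\tau)\in\fh\cap\fa_x$. Hence
$v(x)$ kills $L_x=\Lambda^k\fa_x$, that is, $v$ lies in $S$.

On the other hand, Lemma~\ref{lie} and Zariski density give an element $g$ in the
image of $\rho$ with $\Ad(g)\fh\cap\fa_x=0$. The translate of $v(x)$ by $g$ does not
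kill $L_x$. Thus $\langle v\rangle\not\subset S$. This contradicts
Proposition~\ref{core}.
\end{proof}

\subsection{Changing the representation}

A unitary representation has zero Higgs field, and all its conjugates under
$\Aut(\CC)$ may be unitary as well. We deal with this by passing to a different
representation. The proof follows the counting method of \cite{EG}, with conditions
along curves in place of cohomological rigidity.

\begin{proposition}\label{change}
Let $U=X\setminus D$, and let $\rho:\pi_1(U)\to\GL_N(\CC)$ have non-trivial,
connected, semisimple monodromy group $G$. There is a representation $\rho'$ of rank
$N$ with unbounded image whose monodromy group $G'$ is connected and semisimple,
such that $\dim G'=\dim G$ and $\dim G'_C\le\dim G_C$ for every curve
$C\not\subset D$.
\end{proposition}

\begin{proof}
For a local system $V$ of rank $N$ on a connected variety $Y$ and for $j\ge1$, put
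$$
m_j(Y,V)=\dim H^0\big(Y,\End((V\oplus\mathbf 1)^{\otimes j})\big).
$$
Suppose that the monodromy group is reductive of dimension $e$, with maximal compact
subgroup $K$. The function $|1+\tr|$ on $K$ has a unique maximum, at the identity,
and this maximum is non-degenerate. Laplace's method gives
\begin{equation}\label{laplace}
m_j(Y,V)=\int_K|1+\tr k|^{2j}\,dk\ \sim\ {\rm const}\cdot(N+1)^{2j}j^{-e/2}
\qquad(j\to\infty).
\end{equation}
So the $m_j$ determine $e$. Every irreducible representation of the group occurs in
one of the tensor spaces used. Hence the group is connected if and only if the $m_j$
are unchanged on all connected finite \'etale covers of $Y$.

Let $V$ be the local system of $\rho$. Let $\Sigma$ be the set of isomorphism
classes of local systems $V'$ of rank $N$ on $U$ that have connected semisimple
monodromy group of dimension $\dim G$ and satisfy
\begin{equation}\label{closed}
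m_j(C^\circ,V')\ge m_j(C^\circ,V)\qquad\text{for all $j$ and all }C\not\subset D .
\end{equation}
These conditions are Zariski closed and defined over $\Q$ in
$\Hom(\pi_1(U),\GL_N)$. So it is enough to impose them for finitely many curves
$C_1,\dots,C_m$. The set $\Sigma$ contains $V$ and is stable under $\Aut(\CC)$. By
\eqref{laplace}, any unbounded member of $\Sigma$ proves the proposition. Suppose
that all members are bounded.

\smallskip
\emph{The set $\Sigma$ is finite.} Up to conjugacy, $\GL_N$ has finitely many
connected semisimple subgroups $G'$. The representations with Zariski dense image
are Zariski open in $\Hom(\pi_1(U),G')$ by \cite[Proposition~8.2]{AB}. Thus $\Sigma$
is parametrized by finitely many irreducible varieties. On each of them every trace
function is regular and bounded by $N$, hence constant. So $\Sigma$ is finite. Being
stable under $\Aut(\CC)$, it consists of local systems defined over a number field.

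\smallskip
\emph{The traces are integral.} For each prime $l$ fix an isomorphism
$\overline\Q_l\cong\CC$. As $\pi_1(U)$ is finitely generated, there is a prime
$\ell$ for which all members of $\Sigma$ are defined over the ring of integers of a
finite extension of $\Q_\ell$. Let $\ell'$ be any other prime. Spread out $(X,D)$,
the smooth compactifications of the $C_i^\circ$ with their boundaries, and the maps
$C_i^\circ\to U$. Reduce at a closed point of good reduction whose characteristic
$p$ is prime to $\ell\ell'$ and to the orders of the residual monodromy groups at
$\ell$. Let $Y$ be the reduction of $U$, and let $\overline Y$ be its base change to
$\overline{\mathbb F}_p$.

Grothendieck's specialization map
$\pi_1^{\text{\'et}}(U)\to\pi_1^{\rm tame}(\overline Y)$ is surjective, and it is an
isomorphism on prime-to-$p$ quotients. The same holds compatibly for the
$C_i^\circ$. For $l\in\{\ell,\ell'\}$, let $\Sigma_l$ be the set of classes of tame
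lisse $\overline\Q_l$-sheaves on $\overline Y$ whose pull-back to $U$ lies in
$\Sigma$. The map $\Sigma_l\to\Sigma$ is injective. For $l=\ell$ it is bijective, by
the choice of $p$.

Membership in $\Sigma_l$ depends only on the monodromy groups on $\overline Y$ and
on the reductions of the $C_i^\circ$. Hence Frobenius permutes the finite set
$\Sigma_\ell$. After extending the finite field, it fixes all irreducible
constituents of all members. Each constituent then descends to a lisse sheaf on $Y$
with determinant of finite order \cite[1.3.4, 1.3.14]{Del80}. Such a sheaf is pure
of weight zero \cite{Laf,Del12}. By Drinfeld's theorem \cite{Dri} it has a
companion, that is, a lisse $\overline\Q_{\ell'}$-sheaf with the same characteristic
polynomials of Frobenius at all closed points. Companions of tame sheaves are tame,
by Deligne's compatibility of local monodromy on curves; see
\cite[Section~3]{EG}. Taking direct sums, we attach a tame companion to each member
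of $\Sigma_\ell$. It is pure of weight zero, so its geometric monodromy group has
semisimple identity component \cite[1.3.9, 3.4.1]{Del80}.

Now let $\mathcal F$ be lisse and pure of weight zero on a smooth geometrically
connected variety of dimension $n$ over a finite field. By duality and
\cite[3.3.1]{Del80}, the dimension of its geometric invariants is the number of
reciprocal poles of weight $2n$ of its $L$-function. This dimension is therefore the
same for companions. So companions have the same numbers $m_j$ on $\overline Y$, on
its connected finite \'etale covers, and on the reductions of the $C_i^\circ$. Thus
our companions lie in $\Sigma_{\ell'}$.

The dimensions of the geometric $\Hom$ spaces are preserved as well. For semisimple
objects these dimensions decide isomorphism. We obtain an injection
$\Sigma_\ell\to\Sigma_{\ell'}$, and so $\Sigma_{\ell'}\to\Sigma$ is bijective. In
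particular all members of $\Sigma$ have traces that are integral in
$\overline\Q_{\ell'}$.

\smallskip
Since $\ell'$ was arbitrary and $\Sigma$ is stable under $\Aut(\CC)$, the traces of
$\rho$ are integers of a number field, with all conjugates bounded by $N$. They form
a finite set. The trace is then constant on the connected group $G$, which is
impossible for a non-trivial semisimple group.
\end{proof}

\subsection{Finiteness of negative special curves}

Finite covers do not change the dimensions of monodromy groups. Their effect on the
numerical invariants is as follows. Let $f:Y\to X$ be a generically finite morphism
of smooth projective surfaces that is finite and \'etale over $U$. Let $C$ be a
curve meeting $U$, and let $B\subset Y$ be a curve mapping onto $C$ with degree $k$.
The effective divisor $f^*C-B$ does not contain $B$. Together with \eqref{adj} and
the Hurwitz formula, this gives
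\begin{equation}\label{cover}
B^2\le k\,C^2,\qquad 2\delta(B)\le2k\,\delta(C)+(K_Y-f^*K_X)\cdot B .
\end{equation}
In particular, almost smooth sequences lift to almost smooth sequences.

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{adj} we have $C^2\ge2\delta(C)-2-K_X\cdot C$, so it suffices to prove the
inequality for $\delta$. Finiteness then follows, since there are finitely many
negative curves of bounded degree.

Suppose that the inequality, or its uniform version, fails. Then there is an almost
smooth sequence $(C_n)$ with $C_n$ special for a representation $\rho_n$. Here the
monodromy groups have semisimple identity components of one dimension $e>0$, and
either all $\rho_n$ are equal or $U=X$. Among all such data, on all surfaces, choose
one with $e$ minimal.

Replace each $\rho_n$ by its adjoint representation. After passing to a subsequence,
the Lie algebra $\fg$ is fixed. There are finitely many homomorphisms from
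$\pi_1(U)$ to the finite group of outer automorphisms of $\fg$. So, after a further
subsequence and a cover as in \eqref{cover}, the monodromy groups are connected and
$X\setminus U$ is a simple normal crossing divisor. If $U=X$, the cover is \'etale
and the boundary stays empty.

By Proposition~\ref{change} we may replace the $\rho_n$ by unbounded
representations, making a single choice if they are all equal. The curves remain
special and $e$ is unchanged. Pass again to adjoint representations and to a
subsequence. Then all $\rho_n$ have Zariski dense and unbounded image in one
connected adjoint group $G$, with Lie algebra $\fg$.

We may assume that the largest ideal $\mathfrak n$ of $\fg$ contained in the Lie
algebra of $G_{C_n}$ does not depend on $n$. It is a proper ideal, and $C_n$ is
special for the representation on $\fg/\mathfrak n$. The minimality of $e$ forces
$\mathfrak n=0$. This contradicts Proposition~\ref{unbounded}.
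\end{proof}

The uniform part of the theorem has the following consequence.

\begin{corollary}
Fix $X$ and an integer $e$. All but finitely many negative curves $C\subset X$ have
the following property. Every homomorphism from $\pi_1(X)$ with Zariski dense image
in a connected semisimple group of dimension at most $e$ remains Zariski dense on
the fundamental group of the normalization of $C$.
\end{corollary}

Next we return to Shimura curves.

\begin{corollary}
Let $\mathcal D$ be the bidisc or the two-dimensional ball, and let
$\Gamma\subset\Aut(\mathcal D)^0$ be a lattice. Let $X$ be any smooth projective
surface with a dominant rational map to $\Gamma\backslash\mathcal D$. The curves on
$X$ that dominate totally geodesic curves satisfy the inequalities of
Theorem~\ref{main}. Only finitely many of them are negative.
\end{corollary}

\begin{proof}
Choose $U\subset X$ finite and \'etale over a Zariski open set on which
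$\mathcal D\to\Gamma\backslash\mathcal D$ is unramified. The image of $\pi_1(U)$ in
$\Gamma$ has finite index. By Borel's density theorem it is Zariski dense in
${\rm PGL}_2\times{\rm PGL}_2$ or ${\rm PGL}_3$. The monodromy of a curve as in the
statement stabilizes a totally geodesic disc, so it lies in a proper algebraic
subgroup. The finitely many curves outside $U$ are absorbed in $b$.
\end{proof}

Hodge loci give a further class of examples. Their equidistribution in packets is
studied in \cite{TT}.

\begin{corollary}
Let $U$ carry a polarized integral variation of Hodge structure. The curves along
which there is a Hodge tensor that does not remain Hodge on $U$ satisfy the
inequalities of Theorem~\ref{main}.
\end{corollary}

\begin{proof}
The group $G^0$ is semisimple, by Deligne and Schmid. A tensor that is Hodge at a
very general point of $C$ has finite orbit under $\pi_1(C^\circ)$, because the
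polarization is definite on Hodge tensors. If $C$ is not special, the tensor is
therefore fixed by $G^0$. The theorem of the fixed part, on a finite cover of $U$,
shows that it is Hodge everywhere.
\end{proof}

\begin{example}
Theorem~\ref{main} fails for $\ell$-adic local systems in characteristic $p$. Let
$B$ be a smooth projective curve of genus $g\ge2$ over $\mathbb F_q$. Let $V$ be a
lisse sheaf on an open part of $B$ with geometric monodromy group $\SL_2$. The sum
of its two pull-backs to $B\times B$ has group $\SL_2\times\SL_2$. On the graph of
the $q^n$-Frobenius the two summands are isomorphic. So these graphs are special,
and their self-intersections are $q^n(2-2g)$. The classical counterexample to
bounded negativity thus consists of special curves.
\end{example}

\section{Reductive monodromy groups}\label{s-red}

Semisimplicity of $G^0$ cannot be dropped from Theorem~\ref{main}.

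\begin{example}
As in \cite[Theorem~4.1]{BHK}, let $X$ be the square of an elliptic curve, blown up
at the origin. Define $\rho:\pi_1(X)=\mathbb Z^4\to(\CC^*)^4$ by
$(n_i)\mapsto(2^{n_i})$. Then $G=(\CC^*)^4$. The infinitely many elliptic curves
through the origin give smooth curves on $X$ with $\dim G_C=2$ and $C^2=-1$.
\end{example}

Negativity is bounded in this example, and that is the general rule.

\begin{theorem}\label{reductive}
For every semisimple representation $\rho$ of $\pi_1(U)$, the self-intersections of
the special curves are bounded from below.
\end{theorem}

\begin{proof}
By \eqref{cover} we may assume that the reductive group $G$ is connected and that
$D=X\setminus U$ has simple normal crossings. Theorem~\ref{main} covers the curves
that are special for the adjoint representation. For any other special curve, $G_C$
contains $[G,G]$, so some non-trivial character of $G$ is trivial on $G_C$. This
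character has infinite image on $\pi_1(U)$. Hence $H^1(U,\Q)\to H^1(C^\circ,\Q)$ is
not injective. Its kernel is a non-zero mixed Hodge structure with types among
$(1,0)$, $(0,1)$ and $(1,1)$. So some non-zero form
$\omega\in H^0(\Omega_X^1(\log D))$ pulls back to zero on $C^\circ$. The next lemma
finishes the proof.
\end{proof}

\begin{lemma}
The curves $C\not\subset D$ on which some non-zero
$\omega\in H^0(\Omega_X^1(\log D))$ pulls back to zero have self-intersection
bounded from below.
\end{lemma}

\begin{proof}
In this proof, bounded means bounded independently of $\omega$ and $C$. Let $Z$ be
the divisor of zeros of $\omega$ as a logarithmic form. Let $\omega'$ be the induced
section of $\Omega^1_X(\log D)(-Z)$, and let $W$ be its finite zero scheme. The
degree of $Z$ is bounded. So $Z$ and the normal bundle of the foliation
$\mathcal F=\ker\omega$ lie in finitely many numerical classes. The length of $W$
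and the sum of the Milnor numbers $\mu_x(\mathcal F)$ are second Chern numbers
determined by these classes, so they are bounded too. We may assume that
$C\not\subset Z$.

Let $x\in C\cap(Z\cup W)$. The form $\omega$ is closed, its residues are constant,
and it vanishes at $x$. Hence $\omega=df$ near $x$, with $f$ holomorphic and
$f(x)=0$. The reduced germ $B=\{f=0\}$ contains the germs of $C$ and $Z_{\rm red}$.
For a foliation with a holomorphic first integral one has
$\mu_x(B)=\mu_x(\mathcal F)$, by \cite[Theorem~4]{CLS}. Therefore
$(C\cdot Z_{\rm red})_x\le\mu_x(\mathcal F)$ and
$\mult_xC\le\mu_x(\mathcal F)+1$. In particular $C\cdot Z$ is bounded.

The differential of an equation of $C$ is a section of
$\Omega^1_X(\log D)(C)|_C$, and it is generically proportional to $\omega'$. Their
ratio is a non-zero rational section of $\mathcal O(C+Z)$ on the normalization of
$C$. Its poles lie over $W$. If $W$ has length $w_x$ at $x$, its ideal contains
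$\mathfrak m_x^{w_x}$, so the poles over $x$ have total order at most
$w_x\mult_xC$. Thus
$$
C^2+C\cdot Z\ge-\sum_{x\in W}w_x\mult_xC,
$$
and the right-hand side is bounded.
\end{proof}

Our arguments do not reach the unipotent radical.

\begin{question}
Does Theorem~\ref{reductive} hold for representations that are not semisimple?
\end{question}

\end{document}
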